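\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\begin{document}
\title{Large Deviations for the Mean-field Dynamics\\ of Fermions with Coulomb Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

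\begin{abstract}
\noindent
We consider $N$ fermions in three dimensions in the combined mean-field and semiclassical limit. The interaction is either regular or the Coulomb potential, of either sign and without cutoff. We prove a large deviation principle for the phase-space distribution at any time, and for the particle numbers found in any finite sequence of projective measurements. The rate function is the initial one transported by the Vlasov flow, as predicted by ballistic macroscopic fluctuation theory. The initial state can be a Gibbs state of the ideal gas, which in the Coulomb case is truncated at an arbitrarily high energy. The proof shows, in operator norm, that macroscopic departures from the Vlasov evolution have superexponentially small amplitude.
\end{abstract}

\noindent\textbf{MSC class:} 35Q83, 60F10, 81Q20, 82C10

\section{Introduction}

A kinetic equation describes the most probable behavior of a large quantum system. An experiment that counts particles sees a whole distribution of outcomes, and the tails of this distribution are the subject of large deviation theory. For fermions in the mean-field regime, the most probable behavior has been studied since \cite{NS,Sp}, where the Vlasov equation was derived for smooth interactions. The Hartree--Fock approximation was justified for short times in \cite{EESY} and for all times in \cite{BPS,PP}. Mixed states are treated in \cite{BJPSS}, and derivations of the Vlasov equation by means of Husimi functions can be found in \cite{CLL,CS}. The article \cite{PRSS} covers the Coulomb potential under a hypothesis on the Hartree--Fock solution, and \cite{CLS} covers milder singularities and potentials with an $N$-dependent cutoff. All of these results are laws of large numbers. Large deviation principles for quantum systems are known mainly in equilibrium, see, e.g., \cite{LLS,NR,Og}. Out of equilibrium, the statistics of the transported charge is given by a determinant as long as the fermions do not interact \cite{LL,ABGK}. To determine it for interacting systems is a well-known open problem, see the discussion in \cite{MBHD}. Ballistic macroscopic fluctuation theory \cite{DPSY} proposes an answer: on the exponential scale all randomness sits in the initial state, and each initial fluctuation, however unlikely, is carried along by the macroscopic equation. For classical particles with Lipschitz forces this follows from the contraction principle, because the empirical measure itself solves the Vlasov equation \cite{BH,Do}. For classical point charges in three dimensions, even the law of large numbers has been obtained only very recently, for short times \cite{HL}. In quantum mechanics there is no map from the initial to the final empirical measure, and estimates on reduced density matrices do not see events of probability $e^{-cN}$. The closest rigorous results concern mean-field bosons. The bounds of \cite{KRS,RS} identify the exponential rate to second order in the size of the deviation, and \cite{GRD} gives exponential concentration of the fluctuations. To our knowledge, the present paper gives the first large deviation principle for the mean-field dynamics of interacting fermions. It holds for deviations of any size and for all times.

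Our system consists of $N$ spinless fermions with Hilbert space $\cH_N=L^2_{\mathrm{as}}(\R^{3N})$ and Hamiltonian
\begin{equation}
H_N=-\frac{\eps^2}{2}\sum_{j=1}^N\Delta_j+\frac1N\sum_{i<j}V(x_i-x_j),\qquad \eps=N^{-1/3}.
\end{equation}
We treat two classes of potentials:
\begin{itemize}
\item[(R)] $V\in C^2(\R^3)$ is real and even, and $V$, $\nabla V$, $\nabla^2V$ are bounded;
\item[(C)] $V(x)=\gamma/|x|$ with $\gamma\in\R$.
\end{itemize}
In both cases $H_N$ is self-adjoint on $H^2(\R^{3N})\cap\cH_N$. The time evolution is $U_t=e^{-itH_N/\eps}$. For a gas in a volume of order one, the Pauli principle makes the velocities $-i\eps\nabla_j$ of order one, so that both parts of $H_N$ are of order $N$.

To describe the gas in phase space we use, for $z=(x,v)\in\R^6$, the coherent states $g_z(y)=(\pi\eps)^{-3/4}e^{-|y-x|^2/(2\eps)+iv\cdot y/\eps}$. For $Z=(z_1,\dots,z_N)$ let $g_Z=g_{z_1}\otimes\dots\otimes g_{z_N}$ and $\mu_Z=N^{-1}\sum_j\delta_{z_j}$. We regard $\mu_Z$ as an element of the set $\cM$ of positive measures on $\R^6$ with mass $|\mu|\le1$. With the topology generated by the maps $\mu\mapsto\mu(\phi)=\int\phi\,d\mu$, $\phi\in C_c^\infty(\R^6)$, the space $\cM$ is compact and metrizable. For Borel sets $B\subset\cM$ we define
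\begin{equation}
\Pi(B)=(2\pi\eps)^{-3N}\int dZ\;1_B(\mu_Z)\,|g_Z\rangle\langle g_Z| .
\end{equation}
These operators commute with permutations, and they form a positive operator valued measure (POVM) on $\cH_N$. If the initial state is the density matrix $\Gamma_N$, then
\begin{equation}
P_{N,t}(B)=\tr\big(\Pi(B)\,U_t\Gamma_NU_t^*\big)
\end{equation}
is the law of the empirical measure under the $N$-particle Husimi distribution at time $t$.

The macroscopic evolution is given by the Vlasov equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad E_f=-\nabla V*\rho_f,\qquad\rho_f=\int dv\,f .
\end{equation}
Let $\sigma=(2\pi)^{-3}$, and let $\cF\subset\cM$ be the closed convex set of measures with a density $0\le f\le\sigma$. This bound is the classical form of the Pauli principle. We denote by $\cR$ the set of $f\in\cF$ that have mass one and, in case (C), compact support. No smoothness is required. We rely on the following known result.

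\begin{proposition}\label{prop:flow}
For each $f\in\cR$ there is a unique weakly continuous curve $t\mapsto S_tf\in\cR$, $t\in\R$, that solves \eqref{vlasov} in the sense of distributions with $S_0f=f$ and, in case (C), has supports that are bounded locally uniformly in $t$. The maps $S_t$ form a group.
\end{proposition}

\begin{proof}
For (R) see \cite{BH,Do}. In case (C) existence follows from the propagation of velocity moments \cite{LiPe}, which bounds the field, and hence the support, on finite time intervals. For uniqueness see \cite{Lo}. Negative times are reached by reversing the velocities.
\end{proof}

\section{Main Result}

Probability measures $P_N$ on a compact metric space satisfy a large deviation principle (LDP) with rate function $I$ if $I$ is lower semicontinuous with values in $[0,\infty]$ and
\[
\liminf_{N\to\infty}\frac1N\log P_N(O)\ge-\inf_OI,\qquad\limsup_{N\to\infty}\frac1N\log P_N(K)\le-\inf_KI
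\]
for all open sets $O$ and closed sets $K$. Our only condition on the initial state is the following.

\begin{assumption}\label{ass}
The measures $P_{N,0}$ satisfy an LDP on $\cM$ with a rate function $I$ that is infinite outside $\cR$.
\end{assumption}

The next proposition, proved in Appendix~\ref{app}, provides such states. We write
\[
\Op(a)=(2\pi\eps)^{-3}\int dz\,a(z)|g_z\rangle\langle g_z| ,
\]
and $\norm{\cdot}_{\tr}$ for the trace norm.

\begin{proposition}\label{prop:init}
Let $0\le w\in L^1\cap L^\infty(\R^6)$ with $\sigma|\{w>0\}|>1$, and let $w_N\ge0$ be operators on $L^2(\R^3)$ with $\norm{w_N-\Op(w)}_{\tr}=o(N)$. Let $\Gamma_N$ be the normalized restriction of $w_N^{\otimes N}$ to $\cH_N$. Then $P_{N,0}$ satisfies an LDP with rate function $I=s-\min s$, where
\begin{equation}\label{entropy}
s(f)=\int dz\,\Big(f\log\frac f{\sigma w}+(\sigma-f)\log\frac{\sigma-f}\sigma\Big)
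\end{equation}
for $f\in\cF$ with mass one, and $s=\infty$ otherwise. In particular, Assumption~\ref{ass} holds in case (R), and it holds in case (C) if $w$ has compact support.
\end{proposition}

The choice $w_N=\Op(w)$ allows for arbitrary profiles of temperature and chemical potential. Another example is $w_N=e^{-\beta h}1(h\le E)$ with $h=\frac12(-\eps^2\Delta+x^2)$ and $6^{1/3}<E\le\infty$. For $E=\infty$, $\Gamma_N$ is then the canonical Gibbs state in a harmonic trap, from which the gas is released at time zero.

We also want to count particles at several times. Let $0\le t_1\le\dots\le t_m$, and let $\Omega_1,\dots,\Omega_m\subset\R^3$ be Borel sets whose boundaries have Lebesgue measure zero. Let $P_{\Omega,n}$ be the spectral projection of $\sum_j1_\Omega(x_j)$ for the eigenvalue $n$. If the number of particles in $\Omega_k$ is measured at time $t_k$, for $k=1,\dots,m$, the outcome $\bn=(n_1,\dots,n_m)$ has probability
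\begin{equation}\label{kraus}
p_N(\bn)=\tr\big(M_\bn\Gamma_NM_\bn^*\big),\qquad M_\bn=P_{\Omega_m,n_m}U_{t_m-t_{m-1}}\cdots P_{\Omega_1,n_1}U_{t_1}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $V$ be of class (R) or (C), and let Assumption~\ref{ass} hold.
\begin{itemize}
\item[a)] For every $t\in\R$ the measures $P_{N,t}$ satisfy an LDP on $\cM$ with rate function $I_t(f)=I(S_{-t}f)$ for $f\in\cR$, and $I_t(f)=\infty$ otherwise.
\item[b)] The law of $\bn/N$ under $p_N$ satisfies an LDP on $[0,1]^m$ with rate function
\begin{equation}\label{J}
J(a)=\inf\Big\{I(f):\ f\in\cR,\ \int_{\Omega_k}\rho_{S_{t_k}f}=a_k\ \text{ for }k=1,\dots,m\Big\}.
\end{equation}
\end{itemize}
\end{theorem}

The proof is given in Section~\ref{sec:proof}.

\begin{remark}
Formula \eqref{J} is the prediction of \cite{DPSY} for our model. It contains no trace of the collapse of the state at the intermediate measurements. For $t_1=0$, $t_2=t$ and $\Omega_1=\Omega_2=\Omega$, Varadhan's lemma gives the full counting statistics of the transported charge: for every $\lambda\in\R$,
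\[
\lim_{N\to\infty}\frac1N\log\sum_\bn p_N(\bn)e^{\lambda(n_2-n_1)}=\sup_{f\in\cR}\Big\{\lambda\int_\Omega(\rho_{S_tf}-\rho_f)-I(f)\Big\}.
\]
\end{remark}

\begin{remark}
Both $P_{N,t}$ and the set $\{I_t<\infty\}$ live on probability measures. Hence part a) also holds in the space of probability measures with the weak topology \cite[Lemma~4.1.5]{DZ}.
\end{remark}

Behind Theorem~\ref{thm:main} is a statement about $U_t$ alone. We call a sequence of operators $T_N$ \emph{negligible} if, for every $M$, we have $\norm{T_N}\le e^{-MN}$ for all large $N$.

\begin{theorem}\label{thm:norm}
Let $V$ be of class (R) or (C), $f\in\cR$ and $t\in\R$. For every open $O\ni S_tf$ there is an open $B\ni f$ such that
\begin{equation}
\Pi(O^c)^{1/2}\,U_t\,\Pi(B)^{1/2}\quad\text{is negligible.}
\end{equation}
Consequently, for arbitrary initial states,
\begin{equation}\label{local}
\inf_{O\ni S_tf}\limsup_{N\to\infty}\frac1N\log P_{N,t}(O)=\inf_{B\ni f}\limsup_{N\to\infty}\frac1N\log P_{N,0}(B),
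\end{equation}
where $O$ and $B$ are open. The same holds with $\liminf$ on both sides.
\end{theorem}

\begin{remark}
For the Coulomb potential and the untruncated Gibbs state, \eqref{local} gives the exact rate at every profile in $\cR$, but we do not obtain a full LDP. The rate $I$ is then finite on data of unbounded support and finite energy. For such data the Vlasov--Poisson equation can have several solutions \cite{HWX}, so there is no flow by which $I$ could be transported.
\end{remark}

\section{Structure of the Proof}

Under an exponential tilt the state is no longer typical, and after a measurement it can have infinite energy. All our estimates must therefore hold for every vector in $\cH_N$. The main point is that the Pauli principle alone makes the time derivative of a macroscopic observable a bounded operator, uniformly in $N$, even for the Coulomb potential. We organize the argument around the transitions that are possible on the exponential scale.

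\begin{definition}
For $t\ge0$ let $R_t$ be the set of pairs $(\nu,\mu)\in\cM^2$ such that there are no open sets $O\ni\nu$, $B\ni\mu$ for which $\Pi(O)^{1/2}U_t\Pi(B)^{1/2}$ is negligible.
\end{definition}

Without an energy bound, particles can escape to infinite velocity and still exert a force. We allow for this as follows. For $f\in\cF$ and $\phi\in C_c^\infty(\R^6)$ let
\[
L_\phi(f)=f\big(v\cdot\nabla_x\phi+E_f\cdot\nabla_v\phi\big),\qquad m_\phi(f)=\sup_{y\in\R^3}\int dz\,|\nabla V(x-y)|\,|\nabla_v\phi(z)|\,f(z).
\]
Since $f\le\sigma$ and $\nabla V$ is locally integrable, both are bounded by $C\norm{\phi}_{C^1}$, with $C$ depending only on $V$ and the support of $\phi$.

\begin{definition}
A continuous curve $f:[0,T]\to\cF$ is a generalized solution if, for all $\phi\in C_c^\infty(\R^6)$ and $0\le a<b\le T$,
\begin{equation}\label{gensol}
\Big|f_b(\phi)-f_a(\phi)-\int_a^bds\,L_\phi(f_s)\Big|\le\int_a^bds\,(1-|f_s|)\,m_\phi(f_s).
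\end{equation}
\end{definition}

The proof has three steps.
\begin{itemize}
\item[A)] In Section~\ref{sec:semi} we compare $\Pi$ with exponentials of one-body operators, and we estimate commutators with the singular part of $V$ in trace norm.
\item[B)] In Section~\ref{sec:time} we control the time derivative of exponentially weighted norms. It follows that every pair in $R_t$ is joined by a generalized solution. A Gronwall estimate shows that a generalized solution starting in $\cR$ is the one of Proposition~\ref{prop:flow}.
\item[C)] In Section~\ref{sec:proof} we prove a contraction principle for noncommuting measurements and deduce the theorems.
\end{itemize}

Several ingredients have a history. Commutator bounds of order $N\eps$ in trace norm were introduced for Slater determinants in \cite{BPS}, and adapted to the Coulomb potential in \cite{PRSS}. We apply them to the observable instead of the state, and turn them into many-body bounds by antisymmetry, as in \cite{BPS,PP,LP}. Conjugation with exponential weights goes back to \cite{CT}, and $R_t$ is modeled on the wave front relation of semiclassical analysis \cite{Zw}. Mean-field limits at the level of observables appear in \cite{FGS,GP}. Empirical measures of fermionic Husimi distributions were used for ground states in \cite{GR}. The Gronwall estimate is a dual form of Dobrushin's \cite{Do}, with the logarithmic loss familiar from \cite{Lo}.

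\begin{notation}
Test functions $\phi,\psi\in C_c^\infty(\R^6)$ are real. We write $\bA_\phi=\sum_{j=1}^N\Op(\phi)_j$ and $\Pi[\ell]=\int\ell(\mu)\,\Pi(d\mu)$. Constants $C$ do not depend on $N$. Error terms refer to $N\to\infty$ with all test functions and parameters fixed, and for operators they are meant in norm. We use without comment that $\|\Pi(B)^{1/2}T\|^2$ is monotone and finitely subadditive in $B$.
\end{notation}

\section{Semiclassical Structure}\label{sec:semi}

We recall some standard facts \cite[Chapters~4 and~13]{Zw}. The map $\Op$ preserves positivity, $\Op(1)=1$ and $\tr\,\Op(a)=\sigma N\int a$. Moreover, $\Op(a)$ is the semiclassical Weyl quantization of $e^{\eps\Delta/4}a$. If $a$, $b$ and the potential $u$ are smooth and bounded together with all derivatives, then
\begin{align}
\Op(a)\Op(b)&=\Op(ab)+O(\eps),\label{prod}\\
\tfrac i\eps\big[-\tfrac{\eps^2}2\Delta+u,\Op(\phi)\big]&=\Op(v\cdot\nabla_x\phi-\nabla u\cdot\nabla_v\phi)+O(\eps).\label{comm}
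\end{align}
The corresponding statements hold for two particles, where we write $\Op_2$. Differentiating $e^{-s\Op(\phi)}\Op(e^{s\phi})$ in $s$ and using \eqref{prod} gives
\begin{equation}\label{exp}
\Op(e^{\lambda\phi})=e^{\lambda\Op(\phi)}+O(\eps).
\end{equation}
Antisymmetry enters through the following lemma.

\begin{lemma}\label{lem:anti}
Let $X$ and $T$ be bounded operators on $L^2(\R^3)$. On $L^2_{\mathrm{as}}(\R^{3n})$ we have
\[
\Big\|\sum_{j=1}^nX_j\Big\|\le\norm X_{\tr},\qquad\norm{T^{\otimes n}}^2\le\exp\norm{T^*T-1}_{\tr}.
\]
\end{lemma}

\begin{proof}
The first bound is \cite[Lemma~5.2]{LP}, see also \cite{BPS,PP}. With $X=T^*T-1$ we have $T^*T\le e^X$ and thus $(T^*T)^{\otimes n}\le\exp\sum_jX_j$. This gives the second bound.
\end{proof}

\begin{lemma}\label{lem:static}
Let $\phi$ be a test function and $a,b\in\R$.
\begin{itemize}
\item[a)] For every $\lambda>0$,
\[
\big\|\Pi(\{\mu(\phi)\ge a\})^{1/2}e^{-\lambda\bA_\phi}\big\|\le e^{-\lambda Na+o(N)},\qquad\big\|e^{\lambda\bA_\phi}\Pi(\{\mu(\phi)\le b\})^{1/2}\big\|\le e^{\lambda Nb+o(N)}.
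\]
\item[b)] Suppose that there are $c,c'$ such that $\|e^{\lambda\bA_\phi}T_Ne^{-\lambda\bA_\phi}\|\le e^{N(\lambda c+c')+o(N)}$ for every $\lambda>0$. If $a-b>c$, then $\Pi(\{\mu(\phi)\ge a\})^{1/2}\,T_N\,\Pi(\{\mu(\phi)\le b\})^{1/2}$ is negligible. The conclusion is uniform in any parameter in which the hypothesis is uniform.
\item[c)] Every $\mu\notin\cF$ has a neighborhood $B$ for which $\Pi(B)$ is negligible.
\end{itemize}
\end{lemma}

\begin{proof}
Both operators in \eqref{exp} are bounded below by a positive constant. Therefore
\[
e^{2\lambda Na}\,\Pi(\{\mu(\phi)\ge a\})\le\Pi\big[e^{2\lambda N\mu(\phi)}\big]=\Op(e^{2\lambda\phi})^{\otimes N}\le(1+C\eps)^Ne^{2\lambda\bA_\phi}.
\]
This is the first bound in a). The second follows by replacing $\phi$ with $-\phi$. By a), the norm of the operator in b) is at most $\exp(N(c'-\lambda(a-b-c))+o(N))$, and $\lambda$ is arbitrary. For c), choose $\phi\ge0$ and $a$ with $\mu(\phi)>a>\sigma\int\phi$. Lemma~\ref{lem:anti} gives $\bA_\phi\le\sigma N\int\phi$, so a) applies with arbitrarily large $\lambda$.
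\end{proof}

For $0<r<1$ we split $V=V_r+W_r$. In case (R), $V_r$ is the mollification of $V$ at scale $r$. In case (C), $W_r(x)=\zeta(x/r)V(x)$, where $\zeta$ is smooth, radial, supported in the unit ball and equal to one near the origin. In both cases $V_r$ is even, smooth and bounded together with all derivatives. We have $\norm{\nabla W_r}_\infty\le Cr$ in case (R) and $\norm{\nabla W_r}_1\le Cr$ in case (C).

\begin{lemma}\label{lem:comm}
Let $A=\Op(\phi)$. There is a constant $C$, independent of $N$ and $r$, such that
\begin{equation}\label{near}
\sup_{y\in\R^3}\norm{[W_r(\cdot-y),A]}_{\tr}\le CN\eps\,r^{1/4}.
\end{equation}
If $\Omega$ is a Borel set whose boundary has measure zero, then $\norm{[1_\Omega,A]}_{\tr}=o(N)$.
\end{lemma}

\begin{proof}
Let $\langle q\rangle=(1+|q|^2)^{1/2}$. We first show that, for $W\in L^2+L^\infty$,
\begin{equation}\label{osc}
\norm{[W,A]}_{\tr}\le CN\int\frac{dq}{\langle q\rangle^4}\Big(\int\frac{d\xi}{\langle\xi\rangle^8}\,|W(q+\eps\xi)-W(q)|^2\Big)^{1/2}.
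\end{equation}
The kernel of $A$ is $\eps^{-3}k\big(\frac{x+x'}2,\frac{x-x'}\eps\big)$, where $k$ stays in a bounded set of Schwartz functions. Take $\chi\in C_c^\infty(\R^3)$ with $\int\chi=1$ and let $A_q=\chi((x-q)/\eps)A$. Then
\[
A=N\int dq\,A_q,\qquad[W,A]=N\int dq\,[W-W(q),A_q].
\]
After the unitary change of variables $x=q+\eps\xi$, the operator $A_q$ has the kernel $\chi(\xi)\,k(q+\eps(\xi+\xi')/2,\,\xi-\xi')$. Each Schwartz seminorm of this function of $(\xi,\xi')$ is bounded by $C\langle q\rangle^{-4}$. With $\widetilde W(\xi)=W(q+\eps\xi)-W(q)$ we factorize
\[
\widetilde WA_q=\big(\widetilde W\langle\xi\rangle^{-4}(1-\Delta)^{-1}\big)\big((1-\Delta)\langle\xi\rangle^4A_q\big).
\]
The Hilbert--Schmidt norms of the two factors are at most $C\|\widetilde W\langle\xi\rangle^{-4}\|_2$ and $C\langle q\rangle^{-4}$. The adjoint of $A_q\widetilde W$ is treated in the same way, and \eqref{osc} follows.

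The statement on $1_\Omega$ follows from \eqref{osc} by dominated convergence. In case (R), so does \eqref{near}, because $\norm{\nabla W_r}_\infty\le Cr$. In case (C), the difference $W_r(x)-W_r(q)$ vanishes unless $\min(|x|,|q|)\le r$, and then it is bounded by $C|x-q|/(|x||q|)$. Hence
\[
|W_r(x)-W_r(q)|\le Cr^{1/4}|x-q|\big(|x|^{-5/4}|q|^{-1}+|x|^{-1}|q|^{-5/4}\big).
\]
For $0<p<3$ we have $\int d\xi\,\langle\xi\rangle^{-6}|q+\eps\xi|^{-p}\le C|q|^{-p}$. For $W=W_r(\cdot-y)$ the square root in \eqref{osc} is therefore at most $C\eps r^{1/4}|q-y|^{-9/4}$. Its integral against $\langle q\rangle^{-4}$ is at most $C\eps r^{1/4}$, uniformly in $y$.
\end{proof}

\section{Estimates on the Time Derivative}\label{sec:time}

The time derivative of the observable $\bA_\phi/N$ is
\[
D_\phi=\frac i{N\eps}[H_N,\bA_\phi].
\]
We first show that $D_\phi$ is bounded and almost invariant under exponential weights. This determines the possible transitions over short times, which we then join together.

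\subsection{Estimate on the time derivative of weighted norms}

For $z=(x,v)$ and $z'=(x',v')$ let $b_r(z,z')=v\cdot\nabla_x\phi(z)-\nabla V_r(x-x')\cdot\nabla_v\phi(z)$.

\begin{lemma}\label{lem:gen}
The number $C_\phi=1+\sup_N\norm{D_\phi}$ is finite, and there is a constant $C'_\phi$ such that for all $0<r<1$
\begin{equation}\label{symbol}
\limsup_{N\to\infty}\big\|D_\phi-\Pi[(\mu\otimes\mu)(b_r)]\big\|\le C'_\phi\,r^{1/4}.
\end{equation}
For $\lambda>0$ and $\xi\in\cH_N$, the vector $\xi_t=e^{\lambda\bA_\phi}U_t\xi$ satisfies
\begin{equation}\label{deriv}
\frac d{dt}\norm{\xi_t}^2=2\lambda N\big(\langle\xi_t,D_\phi\xi_t\rangle+o(1)\norm{\xi_t}^2\big),
\end{equation}
where $o(1)$ is uniform in $\xi$ and $t$.
\end{lemma}

\begin{proof}
We drop the index $\phi$ and write $A=\Op(\phi)$. The splitting of $V$ gives $D=D^r+E^r$ with
\begin{align*}
D^r&=\frac1{N(N-1)}\sum_{i\ne j}d_{ij},&d_{12}&=\frac i\eps\Big[-\frac{\eps^2}2\Delta_1+\frac{N-1}NV_r(x_1-x_2),A_1\Big],\\
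E^r&=\frac1{N^2}\sum_j\sum_{i\ne j}X(x_j)_i,&X(y)&=\frac i\eps[W_r(\cdot-y),A].
\end{align*}
By \eqref{comm}, $d_{12}=\Op_2(b_r)+O(\eps)$, so that $D^r=\Pi[(\mu\otimes\mu)(b_r)]+O(\eps)$. By \eqref{prod}, $[A_1+A_2,d_{12}]=O(\eps)$. The operators $A_k$ with $k>2$ commute with $d_{12}$. Hence $e^{s\bA}D^re^{-s\bA}=D^r+O(\eps)$, uniformly for $|s|\le\lambda$.

For the singular part we have
\[
e^{s\bA}E^re^{-s\bA}=\frac1{N^2}\sum_je^{sA_j}\Big(\sum_{i\ne j}\big(e^{sA}X(x_j)e^{-sA}\big)_i\Big)e^{-sA_j}.
\]
The operator $e^{-sA_j}$ preserves the antisymmetry in the variables other than $x_j$. We apply Lemma~\ref{lem:anti} in these variables at fixed $x_j$, and then \eqref{near}. This gives
\begin{equation}
\big\|e^{s\bA}E^re^{-s\bA}\big\|\le N^{-1}e^{4|s|\norm\phi_\infty}\sup_y\norm{X(y)}_{\tr}\le Ce^{4|s|\norm\phi_\infty}r^{1/4}.
\end{equation}
For $s=0$ we obtain \eqref{symbol} and $C_\phi<\infty$. Letting first $N\to\infty$ and then $r\to0$, we also obtain
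\begin{equation}\label{invar}
\sup_{|s|\le\lambda}\big\|e^{s\bA}De^{-s\bA}-D\big\|\to0.
\end{equation}
Since $\bA$ is bounded on the domain of $H_N$, Duhamel's formula yields
\[
\frac i\eps\big[H_N,e^{2\lambda\bA}\big]=Ne^{\lambda\bA}\Big(\int_{-\lambda}^\lambda ds\,e^{s\bA}De^{-s\bA}\Big)e^{\lambda\bA}.
\]
With \eqref{invar} this proves \eqref{deriv} for $\xi$ in the domain of $H_N$. The right-hand side is a bounded operator, so \eqref{deriv} extends to all $\xi$.
\end{proof}

In particular, for large $N$ and all $s\ge0$,
\begin{equation}\label{crude}
\big\|e^{\lambda\bA_\phi}U_se^{-\lambda\bA_\phi}\big\|\le e^{\lambda NC_\phi s}.
\end{equation}
By Lemma~\ref{lem:static}, applied to $\pm\phi$, every pair $(\nu,\mu)\in R_\tau$ thus satisfies
\begin{equation}\label{lip}
\mu,\nu\in\cF\qquad\text{and}\qquad|\nu(\phi)-\mu(\phi)|\le C_\phi\tau .
\end{equation}

\subsection{Estimate on short time steps}

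We call a continuous function $\ell:\cM\to\R$ a \emph{majorant} for $\phi$ if $D_\phi\le\Pi[\ell]+o(1)$.

\begin{lemma}\label{lem:step}
Let $\ell$ be a majorant for $\phi$ and $\eta>0$. There is $\tau_0>0$ such that for all $0<\tau\le\tau_0$ and all $(\nu,\mu)\in R_\tau$
\[
\nu(\phi)-\mu(\phi)\le\tau\big(\ell(\mu)+3\eta\big).
\]
\end{lemma}

\begin{proof}
Since $\ell$ is uniformly continuous, there are test functions $\psi_1,\dots,\psi_n$ such that, for every $\mu$, we have $|\ell(\kappa)-\ell(\mu)|\le\eta$ for all $\kappa$ in
\[
O=\{\kappa:\ |\kappa(\psi_k)-\mu(\psi_k)|<3\ \text{ for all }k\}.
\]
Let $\tau\le\tau_0=1/\max_kC_{\psi_k}$, fix $\lambda>0$, and define
\[
B=\{\kappa:\ |\kappa(\psi_k)-\mu(\psi_k)|<1\ \text{ for all }k,\ \ \kappa(\phi)<\mu(\phi)+\eta\tau\},\qquad X_s=e^{\lambda\bA_\phi}U_s\Pi(B)^{1/2}.
\]
Let $\psi$ be one of the functions $\pm\psi_k$ and $\lambda'>0$. By \eqref{prod}, conjugation with $e^{\lambda'\Op(\psi)}$ changes $e^{\lambda\Op(\phi)}$ by $O(\eps)$. Together with \eqref{crude} this gives, for $0\le s\le\tau$,
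\[
\big\|e^{\lambda'\bA_\psi}\,e^{\lambda\bA_\phi}U_s\,e^{-\lambda'\bA_\psi}\big\|\le\exp\big(N(\lambda'+\lambda\norm\phi_\infty)+o(N)\big).
\]
The set $O^c$ is a union of $2n$ half-spaces. Lemma~\ref{lem:static}b) with $c=1$ shows that $\Pi(O^c)^{1/2}X_s$ is negligible, uniformly in $s\in[0,\tau]$.

We have $\Pi[\ell]\le\ell(\mu)+\eta+2\norm\ell_\infty\Pi(O^c)$. For unit vectors $\xi$ and large $N$, \eqref{deriv} therefore gives
\[
\frac d{ds}\norm{X_s\xi}^2\le2\lambda N(\ell(\mu)+2\eta)\norm{X_s\xi}^2+4\lambda N\norm\ell_\infty\big\|\Pi(O^c)^{1/2}X_s\big\|^2 .
\]
The last term is negligible. We integrate and bound $\norm{X_0}$ by Lemma~\ref{lem:static}a). The result is
\[
\norm{X_\tau}\le e^{\lambda Na_0+o(N)},\qquad a_0=\mu(\phi)+\tau(\ell(\mu)+3\eta).
\]
For $a>a_0$, Lemma~\ref{lem:static}a) now yields
\[
\big\|\Pi(\{\kappa(\phi)>a\})^{1/2}U_\tau\Pi(B)^{1/2}\big\|\le e^{-\lambda N(a-a_0)+o(N)}.
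\]
Since $\lambda$ is arbitrary and $B$ does not depend on it, this operator is negligible. Hence $(\nu,\mu)\notin R_\tau$ if $\nu(\phi)>a_0$.
\end{proof}

\begin{lemma}\label{lem:chain}
If $t>0$ and $(\nu,\mu)\in R_t$, there is a generalized solution with $f_0=\mu$ and $f_t=\nu$.
\end{lemma}

\begin{proof}
We first show that for $0<s<t$ there is a $\kappa$ with $(\nu,\kappa)\in R_{t-s}$ and $(\kappa,\mu)\in R_s$. Otherwise every $\kappa$ has a neighborhood $G$ such that one of the operators
\[
\Pi(O)^{1/2}U_{t-s}\Pi(G)^{1/2},\qquad\Pi(G)^{1/2}U_s\Pi(B)^{1/2}
\]
is negligible for suitable open $O\ni\nu$ and $B\ni\mu$. Choose a finite subcover of $\cM$, refine it to a Borel partition $(G_k)$, and intersect the corresponding sets $O$ and $B$. Inserting $1=\sum_k\Pi(G_k)$ between $U_{t-s}$ and $U_s$ shows that $\Pi(O)^{1/2}U_t\Pi(B)^{1/2}$ is negligible, which is a contradiction.

For every $n$ we thus find $\mu=\mu_0,\mu_1,\dots,\mu_n=\nu$ with $(\mu_{k+1},\mu_k)\in R_{t/n}$. By \eqref{lip}, the piecewise linear interpolations lie in $\cF$ and are equicontinuous. A subsequence converges uniformly to a continuous curve $f$ in $\cF$ from $\mu$ to $\nu$. Summing the bound of Lemma~\ref{lem:step} and passing to the limit gives
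\begin{equation}\label{maj}
f_b(\phi)-f_a(\phi)\le\int_a^bds\,\ell(f_s)
\end{equation}
for every $\phi$ and every majorant $\ell$ for $\phi$.

It remains to choose $\ell$. Let $m^r_\phi$ be defined on $\cM$ like $m_\phi$, with $V_r$ in place of $V$. It is continuous, because the functions $|\nabla V_r(x-y)||\nabla_v\phi(z)|$ of $z$, indexed by $y$, are uniformly Lipschitz and have a common compact support. For a test function $0\le\chi\le1$ let
\begin{align*}
\ell(\kappa)={}&\kappa(v\cdot\nabla_x\phi)-\iint\kappa(dz)\kappa(dz')\,\chi(z')\,\nabla V_r(x-x')\cdot\nabla_v\phi(z)\\
&+(1-\kappa(\chi))\,m^r_\phi(\kappa)+C'_\phi r^{1/4}.
\end{align*}
This function is continuous on $\cM$, and $\ell(\kappa)\ge(\kappa\otimes\kappa)(b_r)+C'_\phi r^{1/4}$ if $|\kappa|=1$. Since $\Pi$ is supported on probability measures, \eqref{symbol} shows that $\ell$ is a majorant. Now let first $\chi\uparrow1$ and then $r\to0$. By the bounds on $\nabla W_r$, the function $\ell$ converges boundedly on $\cF$ to $L_\phi(f)+(1-|f|)m_\phi(f)$. Thus \eqref{maj} for $\pm\phi$ gives \eqref{gensol}.
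\end{proof}

\subsection{The Gronwall estimate}

\begin{lemma}\label{lem:gronwall}
If $f$ is a generalized solution on $[0,T]$ with $f_0\in\cR$, then $f_t=S_tf_0$ for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
Let $\bar f_t=S_tf_0$ and
\[
d(t)=\sup\big\{|f_t(\phi)-\bar f_t(\phi)|:\ \phi\in C_c^\infty,\ \norm\phi_\infty+\norm{\nabla\phi}_\infty\le1\big\}.
\]
By approximation, $d$ controls all bounded Lipschitz test functions. In particular, $1-|f_t|\le d(t)$. In case (C), fix a test function $0\le\chi\le1$ that equals one on the supports of all $\bar f_t$, $t\le T$. If $\norm\phi_\infty\le1$, then
\[
|(f_t-\bar f_t)(\phi)|\le|(f_t-\bar f_t)(\chi\phi)|+f_t(1-\chi)\le|(f_t-\bar f_t)(\chi\phi)|+(\bar f_t-f_t)(\chi).
\]
Up to a constant factor we may therefore restrict the supremum, in case (C), to functions supported in a fixed ball. All constants below depend only on $V$, $T$ and $\bar f$.

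Let $0<\delta<1/e$, $L=\log(1/\delta)$ and $\bar E_s=-\nabla V_\delta*\rho_{\bar f_s}$. This field is smooth in $x$ and continuous in $s$. It satisfies $\|\bar E_s\|_\infty\le C$ and $\|\nabla\bar E_s\|_\infty\le CL$. In case (C) this holds because $\rho_{\bar f_s}$ is bounded with bounded support and $|\nabla^2V_\delta(x)|\le C\max(|x|,\delta)^{-3}$. For $\phi$ as in the supremum, let $\phi_s$, $0\le s\le t$, solve
\[
\partial_s\phi_s+v\cdot\nabla_x\phi_s+\bar E_s\cdot\nabla_v\phi_s=0,\qquad\phi_t=\phi .
\]
Then $\norm{\nabla\phi_s}_\infty\le Ce^{CL(t-s)}$. In case (C) all $\phi_s$ are supported in a ball whose radius $R$ does not depend on $\delta$. We apply \eqref{gensol} on the intervals of a fine partition of $[0,t]$, with $\phi_s$ frozen on each of them, and pass to the limit. This gives
\begin{equation}\label{dual}
|f_t(\phi)-f_0(\phi_0)|\le\int_0^tds\,\Big(f_s\big(|E_{f_s}-\bar E_s|\,|\nabla_v\phi_s|\big)+d(s)\,m_{\phi_s}(f_s)\Big).
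\end{equation}
In both cases $m_{\phi_s}(f_s)\le C\norm{\nabla\phi_s}_\infty$. Next,
\[
E_{f_s}-\bar E_s=-\nabla W_\delta*\rho_{f_s}-\nabla V_\delta*(\rho_{f_s}-\rho_{\bar f_s}).
\]
In case (R) this is bounded pointwise by $C(\delta+d(s))$. In case (C) the first term has $L^1$ norm at most $C\delta$. For the second term, let $\theta$ be a vector field with $|\theta(x)|\le1(|x|\le R)$. The function $y\mapsto\int dx\,\theta(x)\cdot\nabla V_\delta(x-y)$ is bounded by $C$ and has Lipschitz constant at most $CL$. By duality, the $L^1$ norm of the second term on $\{|x|\le R\}$ is at most $CLd(s)$. Since $f_s\le\sigma$ and $\phi_s$ has bounded support, the integrand in \eqref{dual} is, in both cases, at most
\[
Ce^{CL(t-s)}\big(\delta+Ld(s)\big).
\]
The same bound holds for $\bar f$ in place of $f$, without the term $Ld(s)$. Since $f_0=\bar f_0$, we arrive at
\[
d(t)\le C\int_0^tds\,e^{CL(t-s)}\big(\delta+Ld(s)\big).
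\]
Gronwall's lemma gives $d(t)\le CT\delta e^{2CLt}=CT\delta^{1-2Ct}$. Letting $\delta\to0$, we find $d(t)=0$ for $t<1/(2C)$. Finitely many repetitions of the argument cover $[0,T]$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:norm}}\label{sec:proof}

Let $Q$ and $Q'$ be POVMs and $\Gamma$ a density matrix. Insert $1=Q'(O)+Q'(O^c)$ between the two factors of $Q(B)^{1/2}\Gamma^{1/2}$ and take the Hilbert--Schmidt norm. This gives
\begin{equation}\label{compare}
\big(\tr\,\Gamma Q(B)\big)^{1/2}\le\big(\tr\,\Gamma Q'(O)\big)^{1/2}+\big\|Q'(O^c)^{1/2}Q(B)^{1/2}\big\| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Let $t\ge0$. By Lemmas~\ref{lem:chain} and~\ref{lem:gronwall}, or by \eqref{lip} if $t=0$, a pair $(\nu,f)$ can belong to $R_t$ only if $\nu=S_tf$. So for each $\nu\in O^c$ there are open sets $O_\nu\ni\nu$ and $B_\nu\ni f$ for which $\Pi(O_\nu)^{1/2}U_t\Pi(B_\nu)^{1/2}$ is negligible. We cover the compact set $O^c$ by finitely many $O_\nu$ and let $B$ be the intersection of the corresponding $B_\nu$. The case $t<0$ follows by complex conjugation, which reverses time and velocities.

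By \eqref{compare} with $Q=\Pi$ and $Q'=U_t^*\Pi U_t$, we have $P_{N,0}(B)^{1/2}\le P_{N,t}(O)^{1/2}$ up to a negligible error. This gives one inequality in \eqref{local}. The other follows by evolving backwards from time $t$.
\end{proof}

The next lemma replaces the contraction principle.

\begin{lemma}\label{lem:contract}
Let Assumption~\ref{ass} hold. Let $Q_N$ be POVMs on a compact metric space $Y$, and let $\Phi:\cR\to Y$. Suppose that for every $f\in\cR$ and every open $O\ni\Phi(f)$ there is an open $B\ni f$ such that $Q_N(O^c)^{1/2}\Pi(B)^{1/2}$ is negligible. Then the measures $\tr\,\Gamma_NQ_N(\cdot)$ satisfy an LDP with rate function $J(y)=\inf\{I(f):f\in\cR,\ \Phi(f)=y\}$.
\end{lemma}

\begin{proof}
Let $O$ be open, $\Phi(f)\in O$ and $I(f)<\infty$. By \eqref{compare},
\[
\liminf_{N\to\infty}\frac1N\log\tr\,\Gamma_NQ_N(O)\ge\liminf_{N\to\infty}\frac1N\log P_{N,0}(B)\ge-I(f).
\]
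Now let $K$ be closed and $M<\inf_KJ$. The set $\{I\le M\}\subset\cR$ is compact, and $\Phi$ maps it into $K^c$. A finite union of the sets provided by the hypothesis gives an open $B\supset\{I\le M\}$ for which $Q_N(K)^{1/2}\Pi(B)^{1/2}$ is negligible. By \eqref{compare} with $Q'=\Pi$,
\[
\limsup_{N\to\infty}\frac1N\log\tr\,\Gamma_NQ_N(K)\le\limsup_{N\to\infty}\frac1N\log P_{N,0}(B^c)\le-M .
\]
To see that $J$ is lower semicontinuous, it suffices to show that $\Phi$ is continuous on $\{I<\infty\}$. Let $f$, $O$ and $B$ be as in the hypothesis, and suppose that $g\in B\cap\cR$ has $\Phi(g)\notin\overline O$. Then $g$ has an open neighborhood $B'\subset B$ for which both $Q_N(\overline O)^{1/2}\Pi(B')^{1/2}$ and $Q_N(O^c)^{1/2}\Pi(B')^{1/2}$ are negligible. Thus $\Pi(B')$ is negligible, and $I(g)=\infty$. Hence $\Phi$ maps $B\cap\{I<\infty\}$ into $\overline O$.
\end{proof}

We say that contractions $T_N$ \emph{carry $f$ to $g$} if for every open $O\ni g$ there is an open $B\ni f$ such that $\Pi(O^c)^{1/2}T_N\Pi(B)^{1/2}$ is negligible. If $T_N$ carries $f$ to $g$ and $T_N'$ carries $g$ to $h$, then $T'_NT_N$ carries $f$ to $h$. This is seen by inserting $1=\Pi(G)+\Pi(G^c)$ for a small neighborhood $G$ of $g$. Theorem~\ref{thm:norm} states that $U_t$ carries $f\in\cR$ to $S_tf$.

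\begin{lemma}\label{lem:measure}
Let $f\in\cR$, and let $\Omega$ be a Borel set whose boundary has measure zero.
\begin{itemize}
\item[a)] The projections $P_{\Omega,n}$ carry $f$ to $f$, uniformly in $n$.
\item[b)] For every $\eta>0$ there is an open $B\ni f$ such that $P_{\Omega,n}\Pi(B)^{1/2}$ is negligible, uniformly in all $n$ with $|n/N-\int_\Omega\rho_f|\ge\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
a) With $u_\vartheta=e^{i\vartheta1_\Omega}$ we have $P_{\Omega,n}=\frac1{2\pi}\int_0^{2\pi}d\vartheta\,e^{-in\vartheta}u_\vartheta^{\otimes N}$. Let $A=\Op(\phi)$ and $T=e^{\lambda A}u_\vartheta e^{-\lambda A}$. By Lemma~\ref{lem:comm},
\[
\norm{T-u_\vartheta}_{\tr}\le C\norm{[1_\Omega,A]}_{\tr}=o(N)
\]
uniformly in $\vartheta$. Since $\norm T\le C$, also $\norm{T^*T-1}_{\tr}=o(N)$. Lemma~\ref{lem:anti} gives
\[
\big\|e^{\lambda\bA_\phi}P_{\Omega,n}e^{-\lambda\bA_\phi}\big\|\le e^{o(N)}
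\]
for every $\phi$ and $\lambda$, uniformly in $n$. Every open $O\ni f$ contains a set $\{\mu:|\mu(\psi_k)-f(\psi_k)|<2,\ k=1,\dots,l\}$. We define $B$ by the same inequalities with $1$ in place of $2$ and apply Lemma~\ref{lem:static}b) with $c=0$.

b) Let $a=\int_\Omega\rho_f-\eta/2$. Choose a test function $\phi$ and $\theta\in C_c^\infty(\R^3)$ with $0\le\phi(x,v)\le\theta(x)\le1_\Omega(x)$ and $f(\phi)>a$. For $\lambda>0$, the positivity of $\Op$ and \eqref{exp} give
\[
e^{-\lambda1_\Omega}\le e^{-\lambda\theta}\le(1+C\eps)\Op(e^{-\lambda\theta})\le(1+C\eps)\Op(e^{-\lambda\phi})\le(1+C'\eps)e^{-\lambda\Op(\phi)}.
\]
Taking tensor powers, we find $P_{\Omega,n}\le e^{\lambda n+o(N)}e^{-\lambda\bA_\phi}$. For $B=\{\mu(\phi)>a\}$, Lemma~\ref{lem:static}a) yields
\[
\big\|P_{\Omega,n}\Pi(B)^{1/2}\big\|^2\le e^{\lambda(n-Na)+o(N)}.
\]
As $\lambda$ is arbitrary, this is negligible for $n/N\le\int_\Omega\rho_f-\eta$. Since $|f|=1$, the remaining values of $n$ are covered by the same argument for $\Omega^c$ and $N-n$. We intersect the two neighborhoods.
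\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a) we apply Lemma~\ref{lem:contract} with $Y=\cM$, $Q_N=U_t^*\Pi U_t$ and $\Phi=S_t$. Its hypothesis is Theorem~\ref{thm:norm}.

For b) we take $Y=[0,1]^m$ and
\[
Q_N(K)=\sum_{\bn/N\in K}M_\bn^*M_\bn,\qquad\Phi(f)_k=\int_{\Omega_k}\rho_{S_{t_k}f}.
\]
Let $f\in\cR$ and let $O\ni\Phi(f)$ be open. There is $\eta>0$ such that every $\bn$ with $\bn/N\notin O$ has a component with $|n_k/N-\Phi(f)_k|\ge\eta$. Let $T_k$ be the product of the factors to the right of $P_{\Omega_k,n_k}$ in \eqref{kraus}. By Theorem~\ref{thm:norm} and Lemma~\ref{lem:measure}a), $T_k$ carries $f$ to $S_{t_k}f$, uniformly in $\bn$. Let $G_k$ be the neighborhood of $S_{t_k}f$ from Lemma~\ref{lem:measure}b). We can choose one open $B\ni f$ such that $\Pi(G_k^c)^{1/2}T_k\Pi(B)^{1/2}$ is negligible for all $k$. Then
\[
\big\|M_\bn\Pi(B)^{1/2}\big\|\le\big\|P_{\Omega_k,n_k}\Pi(G_k)^{1/2}\big\|+\big\|\Pi(G_k^c)^{1/2}T_k\Pi(B)^{1/2}\big\|
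\]
is negligible, uniformly in $\bn/N\notin O$. There are at most $(N+1)^m$ outcomes, so $Q_N(O^c)^{1/2}\Pi(B)^{1/2}$ is negligible. Lemma~\ref{lem:contract} completes the proof.
\end{proof}

\appendix
\section{Appendix: Large Deviations of the Initial State}\label{app}

The argument is a semiclassical version of the usual computation for ideal gases, compare \cite{LLS}.

\begin{proof}[Proof of Proposition~\ref{prop:init}]
For a test function $\phi$ let $T=\Op(e^\phi)$ and $X=T^{1/2}w_NT^{1/2}$. Let $Z_n(\phi)$ be the trace of $X^{\otimes n}$ on $L^2_{\mathrm{as}}(\R^{3n})$. Then
\[
\int P_{N,0}(d\mu)\,e^{N\mu(\phi)}=\frac{Z_N(\phi)}{Z_N(0)},\qquad\det(1+e^\alpha X)=\sum_{n\ge0}e^{\alpha n}Z_n(\phi).
\]
Uniformly in $z$ we have $\|(T-e^{\phi(z)})g_z\|\le C\sqrt\eps$, and by the spectral theorem also $\|(T^{1/2}-e^{\phi(z)/2})g_z\|\le C\sqrt\eps$. It follows that $\|X-\Op(we^\phi)\|_{\tr}=o(N)$. The map $X\mapsto\tr\log(1+e^\alpha X)$ is Lipschitz in trace norm on positive operators. For $0\le a\in L^1\cap L^\infty$, the Berezin--Lieb inequalities \cite{Si} state that
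\[
\sigma\int\log(1+a)\le\frac1N\tr\log(1+\Op(a))\le\sigma\int\log(1+e^{\eps\Delta/2}a).
\]
Hence, for every $\alpha\in\R$,
\[
h_{N,\phi}(\alpha):=\frac1N\log\det(1+e^\alpha X)-\alpha\ \longrightarrow\ h_\phi(\alpha):=\sigma\int\log(1+we^{\phi+\alpha})-\alpha .
\]
All these functions are convex. Since $\sigma|\{w>0\}|>1$, we have $h_\phi(\alpha)\to\infty$ as $|\alpha|\to\infty$. Thus $\inf h_{N,\phi}\to\min h_\phi$. For large $N$, also $h_{N,\phi}(\alpha)\to\infty$ as $\alpha\to\infty$, so that $Z_{N+1}(\phi)>0$.

Clearly $Z_N(\phi)\le\exp(N\inf h_{N,\phi})$. By Newton's inequalities the sequence $Z_n(\phi)$ is log-concave, so there is an $\alpha$ for which $e^{\alpha n}Z_n(\phi)$ is maximal at $n=N$. For this $\alpha$,
\[
\exp\big(Nh_{N,\phi}(\alpha-1/N)\big)\le e\,Z_N(\phi)\sum_{n\ge0}e^{-n/N}\le e(N+1)Z_N(\phi).
\]
We conclude that
\[
\Lambda(\phi):=\lim_{N\to\infty}\frac1N\log\int P_{N,0}(d\mu)\,e^{N\mu(\phi)}=\min h_\phi-\min h_0 .
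\]
Since $h_\phi''>0$, the implicit function theorem shows that $\Lambda$ is G\^ateaux differentiable. An exponentially tight sequence on a locally convex space whose limiting cumulant generating function $\Lambda$ is finite and G\^ateaux differentiable satisfies an LDP with the Legendre transform $\Lambda^*$ as rate function \cite[Corollary~4.6.14]{DZ}. We apply this to the finite signed measures with the topology induced by $C_c^\infty$, in which $\cM$ is compact. It gives the LDP with
\[
I(\mu)=\min h_0+\sup_{\phi,\alpha}\Big\{\mu(\phi)+\alpha-\sigma\int\log(1+we^{\phi+\alpha})\Big\}.
\]
If $|\mu|<1$, we take $\phi=-\alpha\chi$ and let first $\chi\uparrow1$ and then $\alpha\to\infty$. This shows $I(\mu)=\infty$. If $|\mu|=1$, the expression in braces equals $\mu(\psi)-\sigma\int\log(1+we^\psi)$ with $\psi=\phi+\alpha$. By dominated convergence we may take the supremum over all bounded Borel functions $\psi$. It is infinite unless $\mu$ has a density $f\le\sigma$ that vanishes almost everywhere on $\{w=0\}$. In that case pointwise maximization gives \eqref{entropy}. Finally, $\min I=0$ identifies the additive constant.
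\end{proof}

To check the example of the harmonic trap, let $F(s)=e^{-\beta s}1(s\le E)$ and $w(z)=F(|z|^2/2)$. Then $\sigma|\{w>0\}|=E^3/6$. On the eigenspace of $h$ with eigenvalue $\eps(n+3/2)$, the operator $\Op(w)$ acts as multiplication by $\frac1{(n+2)!}\int_0^\infty ds\,s^{n+2}e^{-s}F(\eps s)$. The Gamma distribution concentrates at its mean, and therefore $\norm{F(h)-\Op(w)}_{\tr}=o(N)$.

\end{document}
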